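\documentclass{amsart}
\usepackage{amssymb,url}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\operatorname{R}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\zar}{\text{Zar}}

\begin{document}

\title[Higher differentials in the coniveau spectral sequence]{Higher differentials in the coniveau spectral sequence}
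\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which differentials in the coniveau spectral sequence of a smooth complex projective variety can be nonzero.
Each differential that is allowed for degree reasons has infinite image on some variety of the smallest possible dimension, for all nonzero coefficient groups at once.
It follows that the bound on Bott torsion in motivic cohomology given by the Beilinson--Lichtenbaum conjecture is optimal in every bidegree.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex variety and let $A$ be an abelian group.
Filtering singular cohomology by the codimension of supports leads to Grothendieck's coniveau spectral sequence
\begin{equation}\label{eq:ss}
E_1^{p,q}(X,A)=\bigoplus_{x\in X^{(p)}}H^{q-p}(x,A)\ \Longrightarrow\ H^{p+q}(X,A),
\end{equation}
where $H^i(x,A)$ is the direct limit of the cohomology groups of the dense Zariski open subsets of $\overline{\{x\}}$.
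Bloch and Ogus \cite{BO} proved that $E_2^{p,q}=H^p(X_{\zar},\R^q\pi_\ast A)$, with $\pi$ the map from the analytic to the Zariski site.
The terms of \eqref{eq:ss} vanish outside the triangle $0\leq p\leq q\leq \dim X$.
Hence the differential
$$
d_r^{p,q}:E_r^{p,q}(X,A)\longrightarrow E_r^{p+r,q-r+1}(X,A)
$$
is zero unless
\begin{equation}\label{eq:range}
p\geq 0\ \ \ \text{and}\ \ \ p+2r-1\leq q\leq \dim X .
\end{equation}

These differentials carry geometric information.
Those that leave the column $p=0$ are the obstructions to extending an unramified class across subvarieties of increasing codimension.
Those that arrive on the diagonal hit the homologically trivial cycles, and their length records how large a subvariety is needed for such a cycle to bound, see \cite{bloch}.

The first case is $d_2^{0,3}$, whose image for $A=\Z$ is the Griffiths group of cycles of codimension two.
It can be nonzero by Griffiths \cite{griffiths} and of infinite rank by Clemens \cite{clemens}.
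For $A=\Q$, longer differentials that arrive on the diagonal are accessible to Hodge theory.
For instance, a cycle that bounds on a divisor has its Abel--Jacobi invariant in the part of the intermediate Jacobian that comes from classes of positive coniveau, and so Griffiths' examples show that $d_r^{0,2r-1}$ can be nonzero for every $r\geq 2$.
We refer to \cite{nori,friedlander} for much finer results of this kind.

Finite coefficients are more delicate, because intermediate Jacobians are divisible.
Bloch and Esnault \cite{BE} used $p$-adic Hodge theory to find examples where $d_2^{0,3}$ is nonzero modulo a prime.
Their method was developed by Schoen \cite{schoen-mod-n}, Rosenschon--Srinivas \cite{RS} and Totaro \cite{totaro}, with the outcome that $d_2^{0,3}$ can have infinite image modulo any prime.
In all examples with finite coefficients that we know of, the differential that is shown to be nonzero lies on the second page.
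This leaves the following problem.

\begin{question}\label{question}
Is \eqref{eq:range} the only restriction on the differentials of the coniveau spectral sequence of smooth projective varieties?
Or does the spectral sequence with finite coefficients degenerate at a page that does not depend on the variety?
\end{question}

Our main result answers this completely.
We write $A^{(\infty)}$ for the direct sum of countably infinitely many copies of $A$.

\begin{theorem}\label{thm:main-intro}
Let $r\geq 2$, $p\geq 0$ and $q\geq p+2r-1$ be integers.
There is a smooth complex projective variety $X$ of dimension $q$ such that, for every abelian group $A$, the image of
$$
d_r^{p,q}:E_r^{p,q}(X,A)\longrightarrow E_r^{p+r,q-r+1}(X,A)
$$
contains a subgroup isomorphic to $A^{(\infty)}$.
\end{theorem}

By \eqref{eq:range}, neither the range of $(p,q)$ nor the dimension can be improved.

Our first application concerns the refined unramified cohomology of Schreieder \cite{Sch-refined}.
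Let $H^q(F_jX,A)$ be the direct limit of the groups $H^q(U,A)$, where $U\subset X$ runs through the open subsets whose complement has codimension greater than $j$.
Then $H^q_{j,nr}(X,A)$ is the image of $H^q(F_{j+1}X,A)$ in $H^q(F_jX,A)$.
These groups form a tower that starts with ordinary cohomology and ends with the classical unramified cohomology $H^q_{0,nr}(X,A)$.
By purity, all classes in $H^q_{j,nr}(X,A)$ come from $X$ as soon as $q\leq 2j+2$.
We show that each of the remaining levels can contribute new unramified classes.

\begin{corollary}\label{cor:refined}
Let $j\geq 0$ and $q\geq 2j+3$.
There is a smooth complex projective variety $X$ of dimension $q$ such that, for every abelian group $A$, the quotient
$$
\frac{\im\left(H^q_{j,nr}(X,A)\to H^q_{0,nr}(X,A)\right)}{\im\left(H^q_{j+1,nr}(X,A)\to H^q_{0,nr}(X,A)\right)}
$$
contains a subgroup isomorphic to $A^{(\infty)}$.
\end{corollary}

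Our second application concerns the cycle class map
$$
\cl:H^i_M(X,\Z/m(n))\longrightarrow H^i(X,\Z/m)
$$
on motivic cohomology with finite coefficients.
Let $\beta\in H^0_M(\operatorname{Spec}\C,\Z/m(1))$ be the Bott element given by a primitive $m$-th root of unity.
By the Beilinson--Lichtenbaum conjecture, which is a theorem of Voevodsky \cite{voevodsky}, the map $\cl$ is injective for $i\leq n+1$.
Its source vanishes for $i>2n$.
In the range in between, the injectivity statement in weight $i-1$ shows that $\ker(\cl)$ is annihilated by $\beta^{i-n-1}$.
This exponent is sharp.

\begin{corollary}\label{cor:bott}
Let $n+2\leq i\leq 2n$.
There is a smooth complex projective variety $X$ of dimension $i-1$ such that the group
$$
\beta^{i-n-2}\cdot\ker\left(\cl:H^i_M(X,\Z/m(n))\to H^i(X,\Z/m)\right)
$$
is infinite for every $m\geq 2$.
\end{corollary}

For $i=2n$, we obtain infinitely many homologically trivial classes in $\CH^n(X)/m$ that are not annihilated by $\beta^{n-2}$.
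In particular, no fixed power of the Bott element kills the kernel of the cycle class map on the Chow groups modulo $m$ of all smooth projective varieties.

All our examples are built from one explicit family.
Let
$$
E_\lambda:\ y^2=x(x-1)(x-\lambda),\ \ \ \lambda\in \C\setminus\{0,1\},
$$
be the Legendre family of elliptic curves.
For $u\in\C\setminus\{0\}$, consider the double cover
$$
B_u:=\{(\lambda,w)\in\C^2\mid w^2=\lambda(\lambda-u),\ \lambda\neq 0,1\}
$$
of its base.
Fix $r\geq 2$ and let $X_u^\circ\to B_u$ be the abelian scheme with fibre $E_\lambda^{2r-2}$ above $(\lambda,w)$.
Let $X_u$ be any smooth projective compactification of $X_u^\circ$; it has dimension $2r-1$.
Given $b\in \C\setminus\{0,1\}$, a point $b^+\in B_u$ above $b$ and an endomorphism $\varphi_b$ of $E_b$ with graph $\Gamma_b\subset E_b^2$, we regard
$$
W_b:=\Gamma_b^{r-1}\subset E_b^{2r-2}
$$
as a subvariety of the fibre above $b^+$.
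It is smooth and projective, of codimension $r$ in $X_u$.
Theorem \ref{thm:main-intro} rests on the following property of these cycles, and on its proof.

\begin{theorem}\label{thm:cycles}
There is a countably infinite set $S\subset \C\setminus\{0,1\}$, together with endomorphisms $\varphi_b$ of $E_b$ for $b\in S$, such that the following holds for all but countably many $u$ with $|u|<1/2$, and for any choice of the points $b^+$.
Let $A$ be an abelian group, let $\Sigma\subset S$ be finite and let $Z\subsetneq X_u$ be a closed subset which contains $W_b$ for all $b\in \Sigma$.
Then the map
$$
A^{\Sigma}\longrightarrow H^{2r}_Z(X_u,A),\ \ \ (a_b)\longmapsto \sum_{b\in\Sigma} a_b[W_b]
$$
is injective.
\end{theorem}

In words, no nontrivial combination of the $W_b$ bounds on a divisor, whatever the coefficients.

The proof is topological and uses no Hodge theory, neither complex nor $p$-adic.
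When $u$ tends to $0$, a real torus of dimension $2r-1$ in $X_u$ shrinks to a point.
For very general $u$, this torus can be moved off any given divisor.
It depends on the path along which $u$ approaches $0$.
We show that the tori attached to two paths which pass on different sides of $b$ differ by a linking sphere of $W_b$.
So this sphere can be moved off any divisor as well, which prevents $W_b$ from bounding there.

Several ingredients go back to earlier work.
The $W_b$ are complex multiplication cycles, as studied by Schoen \cite{schoen-cm}.
Proving the independence of infinitely many cycles through the monodromy around the places where two of them collide is an idea of Clemens \cite{clemens}.
Degenerating elliptic curves to nodal ones in order to detect classes at the generic point is due to Gabber \cite{gabber}.
Lemma \ref{lem:elliptic} below is a topological form of his argument, variants of which appear in \cite{CT-product,Sch-griffiths,AZ}.
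Our use of vanishing tori is also close in spirit to Zharkov's tropical study of the Ceresa cycle \cite{zharkov}.
The method requires very general parameters, and it gives no examples over $\overline{\Q}$.

\section{Conventions and preliminaries}

Algebraic schemes are separated and of finite type over $\C$, and varieties are in addition integral.
Open and closed subsets of an algebraic scheme are understood in the Zariski topology.
Homology and cohomology are the singular theories of the space of complex points.
Homology always has integral coefficients, and we omit Tate twists.
For $Z\subset X$ closed, we put $H^i_Z(X,A):=H^i(X,X\setminus Z;A)$.
Evaluation gives a pairing
$$
\langle-,-\rangle:H^i_Z(X,A)\times H_i(X,X\setminus Z)\longrightarrow A .
$$
A complex number is very general if it lies outside a suitable countable set.
We put $\Delta:=\{\lambda\in \C\mid |\lambda|<1/2\}$ and $\Delta^\ast:=\Delta\setminus\{0\}$.

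\subsection{Movable classes}
Let $X$ be a smooth variety.
The spectral sequence \eqref{eq:ss} belongs to the exact couple formed by the groups
$$
D^{c,i}:=\varinjlim_{Z} H^i_Z(X,A)\ \ \ \text{and}\ \ \ E_1^{c,i-c}=\varinjlim_{Z'\subset Z} H^i(X\setminus Z',X\setminus Z;A),
$$
where $Z$ and $Z'$ run through the closed subsets of codimension $\geq c$ and $>c$, respectively, see \cite[\S 3]{BO}.
The kernel of the natural map $\rho:D^{c,i}\to E_1^{c,i-c}$ is the image of $D^{c+1,i}$.
All differentials vanish on the image of $\rho$, and so any $\xi\in D^{c,i}$ has a class $[\xi]_r\in E_r^{c,i-c}$ on each page.
For $1\leq r\leq c+1$, the boundaries that have been divided out on the $r$-th page are
\begin{equation}\label{eq:boundaries}
\mathcal B_r=\rho\left(\ker(D^{c,i}\to D^{c-r+1,i})\right).
\end{equation}
For $r\leq c$, the image of the differential $d_r$ with target $E_r^{c,i-c}$ is $\mathcal B_{r+1}/\mathcal B_r$.

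\begin{definition}\label{def:movable}
Let $1\leq s\leq c$ and let $W\subset X$ be closed of codimension $\geq c$.
A class $\gamma\in H_i(X,X\setminus W)$ is \emph{$(s,c)$-movable} if it lies in the image of
$$
H_i(X\setminus W',X\setminus Z)\longrightarrow H_i(X,X\setminus W)
$$
whenever $W',Z\subset X$ are closed with $W\cup W'\subset Z$, $\codim Z\geq s$ and $\codim W'>c$.
\end{definition}

\begin{lemma}\label{lem:criterion}
Let $2\leq r\leq c$, let $W\subset X$ be closed of codimension $\geq c$ and let $\xi\in H^i_W(X,A)$.
\begin{enumerate}
\item\label{item:hit} If $\xi$ maps to zero in $H^i_Z(X,A)$ for some closed subset $Z\supset W$ of codimension $\geq c-r$, then $[\xi]_r$ lies in the image of $d_r$.
\item\label{item:detect} If $[\xi]_r=0$, then $\langle\xi,\gamma\rangle=0$ for every $(c-r+1,c)$-movable class $\gamma\in H_i(X,X\setminus W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
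In the first case $\rho(\xi)\in \mathcal B_{r+1}$ by \eqref{eq:boundaries}.
In the second case $\rho(\xi)\in \mathcal B_r$, and so the image of $\xi$ in $D^{c-r+1,i}$ comes from $D^{c+1,i}$.
Thus there are closed subsets $W'$ of codimension $>c$ and $Z\supset W\cup W'$ of codimension $\geq c-r+1$ such that the image of $\xi$ in $H^i_Z(X,A)$ comes from $H^i_{W'}(X,A)$.
Then $\xi$ restricts to zero in $H^i(X\setminus W',X\setminus Z;A)$, while $\gamma$ lifts to the homology of this pair.
\end{proof}

\subsection{Paths towards a degeneration}
The next lemma is the source of all genericity assumptions in this paper.

\begin{lemma}\label{lem:path}
Let $H$ be an algebraic scheme and let $\mathcal U_1,\mathcal U_2$ be algebraic schemes over $\A^1\times H$.
There is a finite set $F\subset \C$ with the following property.
Let $u\in \C\setminus F$ and $h\in H(\C)$, and let $N\subset\C$ be a domain which contains $0$ and $u$.
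Then there are a smooth projective curve $\overline P$, a dense open subset $P\subset \overline P$, a morphism $(v,\eta):P\to \A^1\times H$ and a path $\sigma:[0,1]\to \overline P(\C)$ such that:
\begin{enumerate}
\item $\sigma(t)\in P$ for $t<1$, and $\sigma(0)$ maps to $(u,h)$;
\item $v_t:=v(\sigma(t))$ lies in $N\setminus\{0\}$ for $t<1$, and it tends to $0$ as $t\to 1$;
\item the pullbacks of $\mathcal U_1(\C)$ and $\mathcal U_2(\C)$ to $[0,1)$ are trivial fibre bundles.
\end{enumerate}
\end{lemma}

\begin{proof}
A morphism of algebraic schemes is a topological fibre bundle over a dense open subset of its target, see \cite[Corollaire 5.1]{verdier}.
By noetherian induction, $\A^1\times H$ is a finite disjoint union of irreducible locally closed strata over each of which $\mathcal U_1$ and $\mathcal U_2$ are fibre bundles.
Let $F$ consist of $0$ and of the images in $\A^1$ of those strata that do not dominate $\A^1$.

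For $u\notin F$, the stratum through $(u,h)$ dominates $\A^1$.
It therefore contains an irreducible curve through $(u,h)$ that dominates $\A^1$.
Let $P$ be its normalization, with smooth compactification $\overline P$.
The first coordinate extends to a finite morphism $v:\overline P\to\CP^1$.
Choose a path in $N$ from $u$ to $0$ which, apart from its end points, avoids the finite set $\{0\}\cup v(\overline P\setminus P)$.
Branched covers of Riemann surfaces have the path lifting property, so we get a lift $\sigma$ that starts at a point of $P$ above $(u,h)$.
The first two assertions are then clear, and the third holds because fibre bundles over an interval are trivial.
\end{proof}

\section{Proof of Theorem \ref{thm:cycles}}

\subsection{The vanishing cycle and the set $S$}
Fix a branch of $\sqrt{x-1}$ on the unit disc.
For $0<|\lambda|<|x|<1$, we consider the point
$$
\vartheta(\lambda,x):=\left(x,\ x\sqrt{x-1}\sqrt{1-\lambda/x}\right)\in E_\lambda,
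$$
where the last root is the principal one.
It depends continuously on $(\lambda,x)$.
For $\lambda\in\Delta^\ast$, let $e_\lambda\in H_1(E_\lambda)$ be the class of the loop traced by $\vartheta(\lambda,x)$ for $|x|=3/4$.
Any other radius between $|\lambda|$ and $1$ gives the same class.
The circle $|x|=3/4$ separates the branch points $0,\lambda$ from the branch points $1,\infty$.
So its lift is a non-separating simple closed curve, and $e_\lambda$ is primitive.

\begin{lemma}\label{lem:CM}
There are infinitely many $b\in\Delta^\ast$ such that $E_b$ has an endomorphism $\varphi_b$ for which the intersection number $e_b\cdot \varphi_{b\ast}e_b$ is $\pm1$.
\end{lemma}

\begin{proof}
Write $E_\lambda\simeq \C/(\Z+\Z z)$ with $z$ in the upper half plane, in such a way that $e_\lambda$ corresponds to $1$.
Then $z$ is unique modulo $\Z$, and $Q(\lambda):=\exp(2\pi iz)$ is a holomorphic function on $\Delta^\ast$ with $0<|Q|<1$.
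It extends to $\Delta$, and $|Q(0)|<1$ by the maximum principle.
As the $j$-invariant of $E_\lambda$ has a pole at $\lambda=0$, we must have $Q(0)=0$.
Hence $Q$ takes all sufficiently small nonzero values on $\Delta^\ast$.
In particular, for every large integer $k$ there is some $b\in \Delta^\ast$ with $z=ik$.
Multiplication by $ik$ preserves the lattice $\Z+\Z ik$ and maps $1$ to $ik$, as required.
\end{proof}

We fix a countably infinite set $S$ of such points, together with the endomorphisms $\varphi_b$.
For the rest of this section we also fix a finite subset $\Sigma\subset S$.
There are only countably many choices of $\Sigma$, so the genericity conditions on $u$ are allowed to depend on it.
We always assume $u\in\Delta^\ast\setminus S$ and write
$$
X:=X_u,\ \ \ W:=\bigcup_{b\in \Sigma}W_b,\ \ \ g:=2r-2 .
$$

\subsection{Tori that can be moved off divisors}
For $v\in \Delta^\ast$ and $\Omega\subset\Delta^\ast$, let $B_v(\Omega)$ denote the part of $B_v$ above $\Omega$.
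With $\T:=\{|x_1|=\dots=|x_g|=3/4\}\subset\C^g$, we have a continuous map
$$
\Theta_v:B_v(\Delta^\ast)\times \T\longrightarrow X_v^\circ,\ \ \ ((\lambda,w),x)\longmapsto \left((\lambda,w),\vartheta(\lambda,x_1),\dots,\vartheta(\lambda,x_g)\right).
$$
A loop $\ell$ in $B_v(\Delta^\ast\setminus\Sigma)$ thus gives a cycle $T_v(\ell):=\Theta_v(\ell\times\T)$ of dimension $2r-1$.

We call a smoothly embedded closed disc $N\subset\Delta\setminus\Sigma$ \emph{admissible} if it contains $0$ and $u$ in its interior.
Its boundary then encloses both branch points of the double cover $w^2=\lambda(\lambda-u)$, and hence lifts to two loops in $B_u$.

\begin{lemma}\label{lem:torus}
Let $u\in\Delta^\ast$ be very general.
Let $N$ be an admissible disc and let $\ell$ be a lift of $\partial N$ to $B_u$.
Then for every closed subset $Z$ with $W\subset Z\subsetneq X$, the class of $T_u(\ell)$ lies in the image of
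$$
H_{2r-1}(X\setminus Z)\longrightarrow H_{2r-1}(X\setminus W).
$$
\end{lemma}

\begin{proof}
For $v\in \C$ and a polynomial $G\in\C[\lambda,x_1,\dots,x_g]$, let $O(v,G)\subset \A^{2g+2}$ be defined by
$$
w^2=\lambda(\lambda-v),\ \ \ y_k^2=x_k(x_k-1)(x_k-\lambda),\ \ \ \lambda\notin \{0,1\}\cup\Sigma,\ \ \ G(\lambda,x)\neq 0,
$$
where $k=1,\dots,g$.
The variety $O(u,1)$ is an open subset of $X\setminus W$ which contains $T_u(\ell)$.
Since $\dim Z\leq g$, the projection of $Z\cap O(u,1)$ to the space $\A^{g+1}$ with coordinates $(\lambda,x)$ is not dense.
So there is a nonzero polynomial $G$ with $O(u,G)\subset X\setminus Z$.
It is enough to show that
\begin{equation}\label{eq:claim}
[T_u(\ell)]\in\im\left(H_{2r-1}(O(u,G))\longrightarrow H_{2r-1}(O(u,1))\right).
\end{equation}

Let $H_\delta$ be the variety of nonzero polynomials of degree at most $\delta$.
Let $\mathcal U_2\subset\mathcal U_1$ be the families over $\A^1\times H_\delta$ whose fibres above $(v,G')$ are $O(v,G')\subset O(v,1)$.
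We assume that, for all $\delta$, the number $u$ avoids the finite set provided by Lemma \ref{lem:path}.
Applying that lemma to $(u,G)$ and the interior of $N$, we get a curve $\overline P$ and a path $\sigma$.
We write $(v_t,G_t)$ for the image of $\sigma(t)$, where $t<1$.

Since $v_t$ stays in the interior of $N$, the loop $\ell$ extends to a continuous family of lifts $\ell_t$ of $\partial N$ to $B_{v_t}$.
The cycles $T_{v_t}(\ell_t)$ are all homologous to each other in the pullback of $\mathcal U_1$ to $[0,1)$.
Moreover, the inclusion of any fibre into the pullback of $\mathcal U_1$, or of $\mathcal U_2$, is a homotopy equivalence.
Therefore, \eqref{eq:claim} follows if we find a single $t<1$ such that $T_{v_t}(\ell_t)$ is homotopic in $O(v_t,1)$ to a cycle in $O(v_t,G_t)$.

The coefficients of $G_t$ are the values at $\sigma(t)$ of rational functions on $\overline P$, not all zero.
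We multiply them by a suitable power of a local parameter at $\sigma(1)$, which does not change $O(v_t,G_t)$ for $t$ close to $1$.
After this, $G_t$ converges for $t\to 1$ to a nonzero polynomial $G_1$.
Pick real numbers $a_0>a_1>\dots>a_g>0$ that are linearly independent over $\Q$, and consider the compact torus
$$
K:=\{|\lambda|=\varepsilon^{a_0},\ |x_1|=\varepsilon^{a_1},\ \dots,\ |x_g|=\varepsilon^{a_g}\}.
$$
Distinct monomials have distinct weights with respect to the $a_k$.
Hence, for small $\varepsilon>0$, one term of $G_1$ is larger in absolute value on $K$ than the sum of all others, and so $G_1$ has no zero on $K$.
We fix such an $\varepsilon$, small enough that the disc $|\lambda|\leq \varepsilon^{a_0}$ lies in the interior of $N$.
For $t$ close to $1$, the polynomial $G_t$ has no zero on $K$ either, and $|v_t|<\varepsilon^{a_0}$.

For such a $t$, the annulus $N\setminus\{|\lambda|<\varepsilon^{a_0}\}$ is disjoint from $\{0,v_t\}\cup \Sigma$.
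So $\ell_t$ is homotopic in $B_{v_t}(\Delta^\ast\setminus\Sigma)$ to a lift of the circle $|\lambda|=\varepsilon^{a_0}$.
After this homotopy, we shrink each $|x_k|$ from $3/4$ to $\varepsilon^{a_k}$.
The points $\vartheta(\lambda,x_k)$ remain defined throughout, because $\varepsilon^{a_0}<\varepsilon^{a_k}$.
We have thus deformed $T_{v_t}(\ell_t)$ inside $O(v_t,1)$ to a cycle that lies above $K$, and hence in $O(v_t,G_t)$.
\end{proof}

\subsection{Linking spheres as differences of tori}

\begin{lemma}\label{lem:linking}
For each $b\in\Sigma$, there is a class $\gamma_b\in H_{2r}(X,X\setminus W)$ such that:
\begin{enumerate}
\item $\langle [W_b],\gamma_b\rangle=1$, and $\langle [W_{b'}],\gamma_b\rangle=0$ for $b'\in\Sigma\setminus\{b\}$;
\item the boundary $\partial\gamma_b\in H_{2r-1}(X\setminus W)$ is the class of $T_u(\ell')-T_u(\ell)$, where $\ell$ and $\ell'$ are lifts of the boundaries of two admissible discs.
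\end{enumerate}
\end{lemma}

\begin{proof}
Thickening an arc through $0$, $b$ and $u$, we find a closed disc $N_0\subset\Delta$ which contains these three points in its interior and satisfies $N_0\cap\Sigma=\{b\}$.
Choose an orientation preserving diffeomorphism from $N_0$ to $\{z\in\C\mid |z|\leq 2\}$ that maps $0,b,u$ to $-1,0,1$, respectively.
In this model, let $N$ and $N'$ be thin closed discs around the upper and the lower half of the unit circle.
Both are admissible.

Let $R$ and $R'$ be the closures of $N_0\setminus N$ and $N_0\setminus N'$.
These annuli contain $b$, but no branch point of the double cover.
Fix a lift $\ell_0$ of $\partial N_0$ to $B_u$.
It extends to lifts $\widetilde R$ and $\widetilde R'$ of the two annuli, and
$$
\partial\widetilde R=\ell_0-\ell,\ \ \ \partial\widetilde R'=\ell_0-\ell'
$$
for lifts $\ell$ of $\partial N$ and $\ell'$ of $\partial N'$.
Each of $\widetilde R$ and $\widetilde R'$ contains exactly one point above $b$.
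In $\widetilde R$ it is reached from $\ell_0$ by lifting the segment from $z=-2i$ to $z=0$, and in $\widetilde R'$ by lifting the segment from $z=2i$ to $z=0$.
These segments, together with the right half of $\partial N_0$, form a loop around exactly one branch point.
The two points above $b$ are therefore distinct, and exactly one of them is $b^+$.

Consider the $2r$-chain
$$
\kappa:=\Theta_u(\widetilde R\times\T)-\Theta_u(\widetilde R'\times \T).
$$
Its boundary is $T_u(\ell')-T_u(\ell)$, which lies in $X\setminus W$.
It does not meet $W_{b'}$ for $b'\neq b$, because it lies above $N_0$.
Exactly one of the two annuli passes through $b^+$, and it does so once.
So, up to sign, the intersection number of $\kappa$ with $W_b$ in $X$ is the intersection number in the fibre $E_b^{2r-2}$ of $e_b\times\dots\times e_b$ with $\Gamma_b^{r-1}$.
By Lemma \ref{lem:CM}, the latter is
$$
\pm\left((e_b\times e_b)\cdot\Gamma_b\right)^{r-1}=\pm(e_b\cdot\varphi_{b\ast}e_b)^{r-1}=\pm1 .
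$$
Hence one of the two classes $\pm[\kappa]$ has the required properties, up to exchanging $\ell$ and $\ell'$.
\end{proof}

\begin{proposition}\label{prop:movable}
For very general $u\in\Delta^\ast$, the classes $\gamma_b$ are $(1,r)$-movable.
\end{proposition}

\begin{proof}
Let $W\cup W'\subset Z\subsetneq X$ be closed subsets with $\codim W'>r$.
By Lemmas \ref{lem:torus} and \ref{lem:linking}, the class $\partial\gamma_b$ lifts to a class $\zeta\in H_{2r-1}(X\setminus Z)$.
Since $\partial\gamma_b$ maps to zero in $H_{2r-1}(X)$, so does $\zeta$.
Hence $\zeta=\partial\gamma'$ for some $\gamma'\in H_{2r}(X,X\setminus Z)$.
The image of $\gamma'$ in $H_{2r}(X,X\setminus W)$ has the same boundary as $\gamma_b$, so the two differ by a class that comes from $H_{2r}(X)$.
Correcting $\gamma'$ by this class, we may assume that $\gamma'$ maps to $\gamma_b$.

By Poincar\'e duality, $H_{2r}(X,X\setminus W')\simeq H^{2\dim X-2r}(W',\Z)$, and this group vanishes because $\codim W'>r$.
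The exact sequence of the triple $(X,X\setminus W',X\setminus Z)$ now shows that $\gamma'$ lifts to $H_{2r}(X\setminus W',X\setminus Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
Suppose that $\xi=\sum a_b[W_b]\in H^{2r}_W(X,A)$ maps to zero in $H^{2r}_Z(X,A)$.
By Proposition \ref{prop:movable}, each $\gamma_b$ lifts to $H_{2r}(X,X\setminus Z)$.
Therefore, $a_b=\langle\xi,\gamma_b\rangle=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main-intro}}

Proposition \ref{prop:movable} will account for the differential $d_r^{0,2r-1}$.
We reach the other positions by taking products with elliptic curves and with projective spaces.

\begin{lemma}\label{lem:elliptic}
Let $X$ be a smooth projective variety, let $W\subset X$ be closed of codimension $\geq c$ and let $\gamma\in H_i(X,X\setminus W)$ be $(s,c)$-movable.
Then for very general $u\in\Delta^\ast$, the class
$$
\gamma\times e_u\in H_{i+1}(X\times E_u,(X\setminus W)\times E_u)
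$$
is $(s,c)$-movable.
\end{lemma}

\begin{proof}
Let $\psi_v:X\times E_v\to X\times\CP^1$ be the double cover given by the coordinate $x$.
Let $M$ and $M'$ be closed subschemes of $X\times\CP^1$ of codimension $\geq s$ and $>c$, respectively, and put $L:=M\cup M'\cup (W\times\CP^1)$.
Any pair $(W',Z)$ in $X\times E_u$ as in Definition \ref{def:movable} is contained in a pair of the form $(\psi_u^{-1}M',\psi_u^{-1}L)$.
So it suffices to treat the latter.

The pairs $(M,M')$ are parametrized by countably many projective schemes $H$, namely products of two Hilbert schemes with fixed Hilbert polynomials.
Let $\mathcal U_2\subset \mathcal U_1$ be the families over $\A^1\times H$ whose fibres above $(v,M,M')$ are the complements of $\psi_v^{-1}L$ and $\psi_v^{-1}M'$ in $X\times E_v$ if $v\neq 0,1$, and are empty otherwise.
We assume that $u$ avoids the finite sets attached to all these families by Lemma \ref{lem:path}.
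We apply that lemma to $(u,M,M')$, with $N=\Delta$.
As $H$ is projective, $\eta$ extends to $\overline P$.
We thus get closed subsets $M'_t\subset L_t$ of $X\times \CP^1$, of codimension $>c$ and $\geq s$, for all $t\in[0,1]$, including $t=1$.

The classes $\gamma\times e_{v_t}$ are parallel along the path, and the pullbacks of $\mathcal U_1$ and $\mathcal U_2$ to $[0,1)$ are trivial bundles.
As in the proof of Lemma \ref{lem:torus}, it is therefore enough to find one $t<1$ for which $\gamma\times e_{v_t}$ is represented by a chain that misses $\psi_{v_t}^{-1}M'_t$ and whose boundary misses $\psi_{v_t}^{-1}L_t$.

For a closed subset $C\subset X\times\CP^1$, let $\ini(C)\subset X$ be the intersection of $X\times\{0\}$ with the closure of $C\setminus (X\times\{0\})$.
Its codimension in $X$ is at least the codimension of $C$ in $X\times \CP^1$.
Note also that $\ini(L_1)$ contains $W$ and $\ini(M_1')$.
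Since $\gamma$ is movable, it is represented by a chain $\kappa$ in $X\setminus \ini(M'_1)$ with boundary in $X\setminus\ini(L_1)$.
The supports of $\kappa$ and $\partial\kappa$ are compact.
Hence, for small $\varepsilon>0$, the chain $\kappa\times\{|x|=\varepsilon\}$ misses $M'_1$ and its boundary misses $L_1$.
We fix such an $\varepsilon$.
By compactness again, the same holds with $M'_t$ and $L_t$ in place of $M'_1$ and $L_1$ when $t$ is close to $1$.
For such a $t<1$ we may also assume $|v_t|<\varepsilon$.
The product of $\kappa$ with the loop traced by $\vartheta(v_t,x)$ for $|x|=\varepsilon$ is then the required representative.
\end{proof}

\begin{lemma}\label{lem:projective}
Let $X$, $W$ and $\gamma$ be as in Lemma \ref{lem:elliptic}, and let $o\in\CP^p$ be a point.
Then the class
$$
\gamma\times[\CP^p]\in H_{i+2p}\left(X\times\CP^p,(X\times\CP^p)\setminus (W\times\{o\})\right)
$$
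is $(s+p,c+p)$-movable.
\end{lemma}

\begin{proof}
Let $(W',Z)$ be a pair in $X\times \CP^p$ as in Definition \ref{def:movable}.
Their projections $W'_0\subset Z_0$ to $X$ are closed, of codimension $>c$ and $\geq s$, and $Z_0$ contains $W$.
If $\kappa$ is a chain in $X\setminus W_0'$ with boundary in $X\setminus Z_0$ that represents $\gamma$, then $\kappa\times\CP^p$ misses $W'$ and its boundary misses $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-intro}]
Put $j:=q-p-2r+1\geq 0$.
We choose $u\in\Delta^\ast$ such that Proposition \ref{prop:movable} holds for all finite subsets $\Sigma\subset S$.
Then we choose $u_1,\dots,u_j\in\Delta^\ast$ one after the other, each very general with respect to the previous choices.
The variety
$$
X:=Y\times\CP^p,\ \ \ \text{where}\ \ \ Y:=X_u\times E_{u_1}\times\dots\times E_{u_j},
$$
is smooth and projective of dimension $q$.
Since $e_{u_k}$ is primitive, there are classes $\chi_k\in H^1(E_{u_k},\Z)$ with $\langle\chi_k,e_{u_k}\rangle=1$.
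For $b\in S$, we consider the class
$$
\xi_b:=[W_b]\times\chi_1\times\dots\times\chi_j\times[o]
$$
in integral cohomology with support on $W_b\times E_{u_1}\times\dots\times E_{u_j}\times\{o\}$.
This support has codimension $c:=p+r$, and the degree of $\xi_b$ is $2r+j+2p=p+q+1$.
For every abelian group $A$, we thus get a homomorphism
$$
\Phi:\bigoplus_{b\in S}A\longrightarrow E_r^{p+r,q-r+1}(X,A),\ \ \ (a_b)\longmapsto \Big[\sum_b a_b\xi_b\Big]_r .
$$

We claim that $\Phi$ is injective.
Let $(a_b)$ be an element of its kernel, supported on the finite set $\Sigma\subset S$.
By Proposition \ref{prop:movable} and Lemmas \ref{lem:elliptic} and \ref{lem:projective}, the classes
$$
\gamma_b\times e_{u_1}\times\dots\times e_{u_j}\times[\CP^p],\ \ \ b\in\Sigma,
$$
are $(p+1,p+r)$-movable.
Here we use that there are only countably many pairs $(\Sigma,b)$, so that the $u_k$ can be chosen independently of them.
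Since $c-r+1=p+1$, Lemma \ref{lem:criterion}\eqref{item:detect} shows that these classes pair to zero with $\sum a_{b}\xi_{b}$.
By Lemma \ref{lem:linking}, the values of the pairings are $\pm a_b$.
This proves the claim.

It remains to find a large subgroup that $\Phi$ maps into the image of $d_r^{p,q}$.
As $H^{2r}(X_u,\Z)$ is finitely generated, there is a finite subset $S_0\subset S$ such that, for every $b\in S\setminus S_0$, we have
$$
[W_b]=\sum_{b'\in S_0}n_{bb'}[W_{b'}]\ \ \ \text{in}\ H^{2r}(X_u,\Z)
$$
with integers $n_{bb'}$.
Put $\xi'_b:=\xi_b-\sum_{b'} n_{bb'}\xi_{b'}$.
This class maps to zero in the cohomology of $X$ with support on $Y\times\{o\}$, which has codimension $p=c-r$.
By Lemma \ref{lem:criterion}\eqref{item:hit}, the classes $[a\xi_b']_r$ with $a\in A$ and $b\in S\setminus S_0$ lie in the image of $d_r^{p,q}$.
By the injectivity of $\Phi$, they generate a subgroup isomorphic to $\bigoplus_{b\in S\setminus S_0}A\simeq A^{(\infty)}$.
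\end{proof}

\section{Applications}

\subsection{Extending unramified classes}

\begin{proof}[Proof of Corollary \ref{cor:refined}]
No differential arrives in the column $p=0$, and so $E_r^{0,q}$ is a subgroup of $E_1^{0,q}=H^q(F_0X,A)$.
It consists of those classes whose boundary in $D^{1,q+1}$ comes from $D^{r,q+1}$.
For $r\geq 1$, there are exact sequences
$$
H^q(X,A)\longrightarrow H^q(F_{r-1}X,A)\longrightarrow D^{r,q+1}\longrightarrow H^{q+1}(X,A),
$$
which are compatible for different $r$.
Comparing with the one for $r=1$, we see that $E_r^{0,q}$ is the image of $H^q(F_{r-1}X,A)$.
For $r\geq 2$, this means that
\begin{equation}\label{eq:E_r-refined}
E_r^{0,q}(X,A)=\im\left(H^q_{r-2,nr}(X,A)\longrightarrow H^q_{0,nr}(X,A)\right).
\end{equation}
With $r=j+2$, the quotient in the corollary is thus $E_r^{0,q}/E_{r+1}^{0,q}\simeq\im(d_r^{0,q})$.
Since $q\geq 2j+3=2r-1$, we may take for $X$ the variety from Theorem \ref{thm:main-intro} with $p=0$.
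\end{proof}

\subsection{Bott torsion in motivic cohomology}

\begin{proof}[Proof of Corollary \ref{cor:bott}]
Put $q:=i-1$ and $r:=i-n$.
The inequalities $n+2\leq i\leq 2n$ say that $r\geq 2$ and $q\geq 2r-1$.
Let $X$ be the variety from Theorem \ref{thm:main-intro} for these values and $p=0$.

We use the chosen root of unity to trivialize $\mu_m$, and we identify \'etale and singular cohomology with coefficients in $\Z/m$.
Let $K:=\R\pi_\ast\Z/m$.
The Beilinson--Lichtenbaum conjecture provides isomorphisms
$$
H^i_M(X,\Z/m(t))\simeq H^i(X_{\zar},\tau_{\leq t}K)
$$
for all $t\geq 0$, see \cite{voevodsky} and \cite[Corollary 1.2]{GL}.
Under these, multiplication by $\beta$ is induced by $\tau_{\leq t}K\to\tau_{\leq t+1}K$, and $\cl$ is induced by $\tau_{\leq t}K\to K$.
The truncation triangles thus give isomorphisms
\begin{equation}\label{eq:kernel}
\ker\left(H^i_M(X,\Z/m(t))\stackrel{\cl}{\to} H^i(X,\Z/m)\right)\simeq \frac{H^q(X_{\zar},\tau_{\geq t+1}K)}{\im H^q(X,\Z/m)},
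\end{equation}
which turn $\beta$ into the map induced by $\tau_{\geq t+1}K\to \tau_{\geq t+2}K$.

Alexandrou and Schreieder \cite[Theorem 1.2]{AS} constructed canonical isomorphisms
$$
H^q(X_{\zar},\tau_{\geq t+1}K)\simeq H^q_{q-t-1,nr}(X,\Z/m),
$$
as had been conjectured by Kok and Zhou \cite{KZ}.
These are defined by restriction to open subsets, and so for $t\leq q-1$ they are compatible with the natural maps from both sides to $H^q(F_0X,\Z/m)$.
We apply this to $t=n$ and to $t=q-1=n+r-2$.
We find that \eqref{eq:kernel} identifies multiplication by $\beta^{r-2}$ on the kernel of $\cl$ in weight $n$ with the restriction map
$$
\frac{H^q_{r-2,nr}(X,\Z/m)}{\im H^q(X,\Z/m)}\longrightarrow \frac{H^q_{0,nr}(X,\Z/m)}{\im H^q(X,\Z/m)} .
$$
By \eqref{eq:E_r-refined}, its image is $E_r^{0,q}/E_\infty^{0,q}$.
This group surjects onto $\im(d_r^{0,q})$, which is infinite by Theorem \ref{thm:main-intro}.
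As $r-2=i-n-2$, the corollary follows.
\end{proof}

\begin{thebibliography}{Scho02}

\bibitem[AS24]{AS}
Th.\ Alexandrou and S.\ Schreieder, {\em Truncated pushforwards and refined unramified cohomology}, arXiv preprint, 2024.

\bibitem[AZ25]{AZ}
Th.\ Alexandrou and L.\ Zhou, {\em Torsion higher Chow cycles modulo $\ell$}, arXiv:2503.20004, to appear in J.\ Algebraic Geom.

\bibitem[Blo85]{bloch}
S.\ Bloch, {\em Algebraic cycles and values of $L$-functions II}, Duke Math.\ J.\ \textbf{52} (1985), 379--397.

\bibitem[BE96]{BE}
S.\ Bloch and H.\ Esnault, {\em The coniveau filtration and non-divisibility for algebraic cycles}, Math.\ Ann.\ \textbf{304} (1996), 303--314.

\bibitem[BO74]{BO}
S.\ Bloch and A.\ Ogus, {\em Gersten's conjecture and the homology of schemes}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ \textbf{7} (1974), 181--201.

\bibitem[Cle83]{clemens}
H.\ Clemens, {\em Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ.\ Math.\ IH\'ES \textbf{58} (1983), 19--38.

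\bibitem[CT19]{CT-product}
J.-L.\ Colliot-Th\'el\`ene, {\em Cohomologie non ramifi\'ee dans le produit avec une courbe elliptique}, Manuscripta Math.\ \textbf{160} (2019), 561--565.

\bibitem[Fri00]{friedlander}
E.\ M.\ Friedlander, {\em Relative Chow correspondences and the Griffiths group}, Ann.\ Inst.\ Fourier \textbf{50} (2000), 1073--1098.

\bibitem[Gab02]{gabber}
O.\ Gabber, appendix to: J.-L.\ Colliot-Th\'el\`ene, {\em Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees}, Enseign.\ Math.\ \textbf{48} (2002), 127--146.

\bibitem[GL01]{GL}
T.\ Geisser and M.\ Levine, {\em The Bloch--Kato conjecture and a theorem of Suslin--Voevodsky}, J.\ Reine Angew.\ Math.\ \textbf{530} (2001), 55--103.

\bibitem[Gri69]{griffiths}
P.\ Griffiths, {\em On the periods of certain rational integrals I, II}, Ann.\ of Math.\ \textbf{90} (1969), 460--541.

\bibitem[KZ23]{KZ}
K.\ Kok and L.\ Zhou, {\em Higher Chow groups with finite coefficients and refined unramified cohomology}, arXiv preprint, 2023.

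\bibitem[Nor93]{nori}
M.\ V.\ Nori, {\em Algebraic cycles and Hodge theoretic connectivity}, Invent.\ Math.\ \textbf{111} (1993), 349--373.

\bibitem[RS10]{RS}
A.\ Rosenschon and V.\ Srinivas, {\em The Griffiths group of the generic abelian $3$-fold}, in: Cycles, motives and Shimura varieties, Tata Inst.\ Fund.\ Res., Mumbai, 2010, 449--467.

\bibitem[Scho86]{schoen-cm}
C.\ Schoen, {\em Complex multiplication cycles on elliptic modular threefolds}, Duke Math.\ J.\ \textbf{53} (1986), 771--794.

\bibitem[Scho02]{schoen-mod-n}
C.\ Schoen, {\em Complex varieties for which the Chow group mod $n$ is not finite}, J.\ Algebraic Geom.\ \textbf{11} (2002), 41--100.

\bibitem[Schr23]{Sch-refined}
S.\ Schreieder, {\em Refined unramified cohomology of schemes}, Compositio Math.\ \textbf{159} (2023), 1466--1530.

\bibitem[Schr24]{Sch-griffiths}
S.\ Schreieder, {\em Infinite torsion in Griffiths groups}, J.\ Eur.\ Math.\ Soc.\ (2024), DOI 10.4171/JEMS/1419.

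\bibitem[Tot16]{totaro}
B.\ Totaro, {\em Complex varieties with infinite Chow groups modulo $2$}, Ann.\ of Math.\ \textbf{183} (2016), 363--375.

\bibitem[Ver76]{verdier}
J.-L.\ Verdier, {\em Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent.\ Math.\ \textbf{36} (1976), 295--312.

\bibitem[Voe11]{voevodsky}
V.\ Voevodsky, {\em On motivic cohomology with $\Z/l$-coefficients}, Ann.\ of Math.\ \textbf{174} (2011), 401--438.

\bibitem[Zha15]{zharkov}
I.\ Zharkov, {\em $C$ is not equivalent to $C^-$ in its Jacobian: a tropical point of view}, Int.\ Math.\ Res.\ Not.\ (2015), 817--829.

\end{thebibliography}
\end{document}
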